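\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\m}{\mathsf m}
\newcommand{\q}{\mathfrak q}
\newcommand{\g}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\Lip}{\mathrm{Lip}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title[Selberg's $3/16$ theorem at every level]{Selberg's $3/16$ theorem at every level for geometrically finite thin subgroups of $\SO(n,1)$}
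\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma<\SO(n,1)^\circ$ be a Zariski dense geometrically finite group given by matrices over the integers of a number field. We show that the frame flows on all its congruence covers mix exponentially with a single rate and a single constant. No level is excluded, no power of the level appears in the error term, and nothing is assumed about the dimension, the cusps, or the trace field. This removes the restrictions in theorems of Oh--Winter and Sarkar.

The proof has two independent parts. First, a family of finite covers of $\Gamma\backslash\mathbb H^n$ is uniformly exponentially mixing if and only if its Schreier graphs are expanders. Second, every finitely generated subgroup of $\GL_N(\Z)$ with semisimple Zariski closure expands modulo all integers. The latter answers the semisimple case over $\Z$ of a question of Salehi Golsefidy and Varj\'u.
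\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Historical background}
Selberg \cite{Sel65} showed that no congruence cover of the modular surface has a Laplace eigenvalue in $(0,\frac3{16})$. In dynamical terms, the geodesic flows of all these covers mix exponentially at a common rate. His theorem holds at every level, without exception.

Bourgain--Gamburd--Sarnak \cite{BGS11} used expander graphs to obtain an analogue for thin subgroups of $\SL_2(\Z)$ with critical exponent greater than $\frac12$. Mohammadi--Oh \cite{MO15} and Edwards--Oh \cite{EO21} treated large critical exponents in higher dimensions by representation theory. For small exponents one needs dynamical arguments going back to Dolgopyat \cite{Dol98}. In this way uniform exponential mixing was proved by Oh--Winter \cite{OW16} for convex cocompact surfaces, by Sarkar \cite{Sar22} for frame flows of convex cocompact manifolds, and recently by Sarkar \cite{Sar26} in the presence of cusps.

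The theorems of \cite{Sar22,Sar26} are the most general ones we know of. They fall short of Selberg's in four ways.
\begin{enumerate}
\item The level $\q$ must be coprime to an unspecified ideal.
\item It must be square-free unless expansion modulo all integers is available. This is known for absolutely simple groups \cite{HdS24}, which leaves out, for instance, $n=3$.
\item The trace field must be the whole field of definition $\K$. With cusps, one needs $\K=\Q$ if $n=3$, and an additional assumption on the symbolic coding if $\K\ne\Q$.
\item The error term has a factor $N_\K(\q)^C$.
\end{enumerate}
In this paper we remove all four.

\subsection{Main result}
Let $n\ge2$ and $G=\SO(n,1)^\circ$. For a Zariski dense torsion-free geometrically finite subgroup $\Gamma<G$, the frame flow is right translation on $\Gamma\backslash G$ by a one-parameter group $\{a_t\}$. It preserves the Bowen--Margulis--Sullivan probability measure $\m$. For $\alpha\in(0,1]$ we write $\|\cdot\|_\alpha$ for the supremum norm plus the $\alpha$-H\"older constant.

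Let $\K\subset\R$ be any number field, let $\mathbf G<\GL_N$ be a connected semisimple group over $\K$, and let $\tilde\pi:\mathbf G\to\SO(n,1)$ be an isogeny over $\R$. Suppose that $\Gamma=\tilde\pi(\tilde\Gamma)$ with $\tilde\Gamma<\mathbf G(\cO_\K)$. For a nonzero ideal $\q\subset\cO_\K$ put
\[
\Gamma_\q=\tilde\pi(\{\gamma\in\tilde\Gamma:\gamma\equiv1\bmod\q\}),
\]
and let $\m_\q$ be the lift of $\m$ to $\Gamma_\q\backslash G$, normalized to be a \emph{probability} measure. Simply connected $\mathbf G$ gives the covers of \cite{Sar22,Sar26}.

\begin{theorem}\label{thm:main}
For every $\alpha\in(0,1]$ there exist $\eta>0$ and $C>0$ such that for all nonzero ideals $\q\subset\cO_\K$, all $\phi,\psi\in C^\alpha(\Gamma_\q\backslash G,\R)$, and all $t>0$,
\[
\left|\int_{\Gamma_\q\backslash G}\phi(xa_t)\psi(x)\,d\m_\q(x)-\m_\q(\phi)\m_\q(\psi)\right|\le Ce^{-\eta t}\|\phi\|_\alpha\|\psi\|_\alpha .
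\]
\end{theorem}

We deduce this from a dynamical theorem with no arithmetic in it and an arithmetic theorem with no dynamics in it. Fix a finite generating set $S$ of a group $\Gamma$. A unitary representation $(\pi,\cH)$ has \emph{gap $\kappa>0$} if $\sum_{s\in S}|\pi(s)v-v|^2\ge\kappa^2|v|^2$ for all $v\in\cH$. A \emph{section} is a map $F:G\to\cH$ with $F(\gamma g)=\pi(\gamma)F(g)$ for all $\gamma\in\Gamma$.

\begin{theorem}\label{thm:twisted}
Let $\Gamma<G$ be any Zariski dense torsion-free geometrically finite subgroup. For all $\kappa>0$ and $\alpha\in(0,1]$ there exist $\eta>0$ and $C>0$ such that for every unitary representation with gap $\kappa$, all sections $F,F'$, and all $t>0$,
\[
\left|\int_{\Gamma\backslash G}\langle F(ga_t),F'(g)\rangle\,d\m(g)\right|\le Ce^{-\eta t}\|F\|_\alpha\|F'\|_\alpha .
\]
\end{theorem}

\begin{theorem}\label{thm:expansion}
Let $\Gamma<\GL_N(\Z)$ be finitely generated, and suppose that the identity component of its Zariski closure is semisimple. Let $\Gamma(q)$ be the kernel of reduction modulo $q$. Then the representations $\ell^2_0(\Gamma/\Gamma(q))$, $q\ge1$, have a common gap. Equivalently, the Cayley graphs of $\Gamma/\Gamma(q)$ are expanders.
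\end{theorem}

\begin{remark}
Salehi Golsefidy--Varj\'u \cite[Question 2]{GV12} asked for Theorem \ref{thm:expansion} with ``perfect'' in place of ``semisimple''. It was known for square-free $q$ \cite{GV12}, and for prime powers and bounded powers of square-free integers \cite{Gol19}. For all $q$ it was known when the Zariski closure is $\SL_N$ \cite{BV12}, absolutely simple \cite{HdS24}, or a product of two or three copies of $\SL_2$ \cite{TZ23,Zha24}. He and de Saxc\'e point out in \cite{HdS25} that their equidistribution theorem on the torus can be used for this question, following \cite{BV12}, and they express the hope of doing so in a later paper. We know of no such paper, and the semisimple case is named as a missing ingredient in \cite{Sar26}. Our proof follows the route they indicate.
\end{remark}

\begin{remark}
As in \cite{OW16,Sar22,Sar26}, the rate $\eta$ is not explicit. We obtain no analogue of the number $\frac3{16}$ itself.
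\end{remark}

\subsection{Applications}
Let $\Gamma$ be as in Theorem \ref{thm:twisted}. For a subgroup $\Gamma'<\Gamma$, let $\m'$ be the lift of $\m$ to $\Gamma'\backslash G$, of total mass $[\Gamma:\Gamma']$. A function $\phi$ on $\Gamma'\backslash G$ defines a section $F_\phi$ of $\ell^2(\Gamma'\backslash\Gamma)$ by $F_\phi(g)(\Gamma'\gamma)=\phi(\gamma g)$. Put $\|\phi\|_{\alpha,2}=\|F_\phi\|_\alpha$. Then
\begin{equation}\label{eq:norms}
\|\phi\|_{\alpha,2}\le[\Gamma:\Gamma']^{1/2}\|\phi\|_\alpha .
\end{equation}

\begin{theorem}\label{thm:covers}
Let $\mathcal F$ be any family of finite index subgroups of $\Gamma$ and let $\alpha\in(0,1]$. The following are equivalent.
\begin{enumerate}
\item The representations $\ell^2_0(\Gamma'\backslash\Gamma)$, $\Gamma'\in\mathcal F$, have a common gap.
\item There exist $\eta,C>0$ such that for all $\Gamma'\in\mathcal F$, $\phi,\psi\in C^\alpha(\Gamma'\backslash G,\R)$, and $t>0$,
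\[
\left|\int\phi(xa_t)\psi(x)\,d\m'(x)-\frac{\m'(\phi)\m'(\psi)}{[\Gamma:\Gamma']}\right|\le Ce^{-\eta t}\|\phi\|_{\alpha,2}\|\psi\|_{\alpha,2}.
\]
\end{enumerate}
\end{theorem}

This is a dynamical counterpart of the theorem of Brooks \cite{Bro86} on eigenvalues of covers. The closest earlier result is that of Soares \cite{Soa21}, who obtained a uniform resonance-free strip for covers of convex cocompact surfaces given by two-sided expanders.

Theorem \ref{thm:twisted} also applies to infinite covers. If $\Gamma'$ is normal with nonamenable quotient, then $\ell^2(\Gamma'\backslash\Gamma)$ has a gap. So correlations of compactly supported H\"older functions on $\Gamma'\backslash G$ decay exponentially.

\subsection{Outline of the proof of Theorem \ref{thm:main}}
We use no symbolic coding. Our transfer operator flows for time about $T$ and then averages over a piece of unstable horosphere. It acts on sections over the frame bundle, so the whole group $\Gamma$ is visible and the return trajectory subgroups of \cite{Sar22,Sar26} do not arise. Working directly with leafwise measures, and controlling cusps by a drift function in the style of Eskin--Margulis \cite{EM04}, is inspired by Khalil \cite{Kha23}.

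At large frequencies the gain comes from a fractal uncertainty principle, an idea due to Dyatlov--Zahl \cite{DZ16}. It is an $L^2$ bound that does not involve $\pi$. As in Bourgain--Dyatlov \cite{BD17}, we obtain it from Fourier decay of the Patterson--Sullivan measure. Such decay is known for convex cocompact groups \cite{BD17,LNP21,Kha24}. We derive the form we need from exponential mixing on the single manifold $\Gamma\backslash G$ \cite{SW21,LPS25}, in the spirit of the renewal arguments of Li \cite{Li18}. At bounded frequencies, a failure of contraction produces an eigenfunction with values in an ultrapower of $\pi$. The Hopf argument and the Brin holonomy group (compare \cite{Win15}) turn it into an invariant vector.

For Theorem \ref{thm:expansion} we use the method of Bourgain--Gamburd \cite{BG08} and, like Bourgain--Varj\'u \cite{BV12}, separate the primes dividing $q$ to small and to large powers. For the large powers we filter by the powers of an ideal in a product of number rings, chosen to fit one short word. This is what handles groups that are not absolutely simple. The two sets of primes are then joined by iterated commutators.

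\subsection{Organization of the paper}
Section \ref{sec:prelim} contains the background and two lemmas on expanding horospheres. Section \ref{sec:fup} proves the uncertainty principle, and Section \ref{sec:transfer} the spectral bounds. Theorems \ref{thm:twisted} and \ref{thm:covers} are deduced in Section \ref{sec:mixing}. Section \ref{sec:expansion}, which can be read on its own, proves Theorem \ref{thm:expansion}. Section \ref{sec:end} finishes the proof of Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}
Until the end of Section \ref{sec:mixing}, $\Gamma$ is as in Theorem \ref{thm:twisted}. In Sections \ref{sec:prelim}--\ref{sec:transfer}, the constants in $\ll$, $\asymp$, and $O(\cdot)$ never depend on a representation.

Write $\mathbb H^n=G/K$ with base point $o$, and give $G$ a left $G$-invariant, right $K$-invariant metric $d$ lifting the hyperbolic one. Let $A=\{a_t\}$, let $M\cong\SO(n-1)$ be its centralizer in $K$, and put $L=AM$. Give $\mathfrak l=\Lie(L)$ an invariant inner product in which the generator of $A$ is a unit vector orthogonal to $\Lie(M)$. Parametrize the horospherical subgroups by $x,y\in\R^{n-1}$ so that $M$ acts by rotations and
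\[
a_{-t}n_xa_t=n_{e^tx},\qquad a_{-t}\bar n_ya_t=\bar n_{e^{-t}y}.
\]
We write $[y,x]\in\mathfrak l$ for the bracket of $\log\bar n_y$ and $\log n_x$. These brackets span $\mathfrak l$. Let $B_R\subset\R^{n-1}$ be the ball of radius $R$ about $0$, let $\chi(x)=\max(0,1-|x|)$, and let $U_tf(g)=f(ga_t)$. We write $\|\cdot\|_\Lip$ for $\|\cdot\|_\alpha$ with $\alpha=1$.

\subsection{Geometrically finite groups}
Let $\Lambda$ be the limit set, $\delta$ the critical exponent, and $g^\pm$ the endpoints of the geodesic of a frame $g$. Put $\Omega=\{g\in G:g^\pm\in\Lambda\}$, so that $\supp\m=\Gamma\backslash\Omega$. Fix a $\Gamma$-invariant family of disjoint horoballs at the parabolic fixed points. Let $h(g)$ be the distance from $go$ to the complement of their union, and put $V=e^h$. Then $h$ is $1$-Lipschitz, and $d(go,\Gamma o)=h(g)+O(1)$ on $\Omega$ (see \cite{Bow93}). Thus $V$ is proper on $\Gamma\backslash\Omega$. Without cusps, $V=1$.

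\subsection{Patterson--Sullivan and Bowen--Margulis--Sullivan measures}
Let $\mu^{\rm PS}_o$ be the Patterson--Sullivan measure and $b_\xi$ the Busemann function. Define a measure on $\R^{n-1}$ by
\[
d\mu_g(x)=e^{\delta b_{(gn_x)^+}(o,gn_xo)}\,d\mu_o^{\rm PS}((gn_x)^+).
\]
For $g\in\Omega$ its support is $\{x:gn_x\in\Omega\}$. We have $\mu_{\gamma g}=\mu_g$ for $\gamma\in\Gamma$. The measures $\mu_{gn_x}$, $\mu_{gm}$, and $e^{-\delta t}\mu_{ga_t}$ are the images of $\mu_g$ under translation by $-x$, a rotation, and dilation by $e^t$. The $\mu_g$ are leafwise measures for $\m$, so
\begin{equation}\label{eq:sym}
d\mu_g(x)\,d\m(g)\ \text{ is invariant under }\ (g,x)\mapsto(gn_x,-x).
\end{equation}
Define $\bar\mu_g$ in the same way from $\bar n_y$ and backward endpoints. Right translation by an element of $K$ that inverts $A$ preserves $\Omega$, $V$, and $\m$ and exchanges the two families. So everything we prove for $\mu_g$ holds for $\bar\mu_g$ with time reversed.

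Fix a small $r_0>0$. If $|x|\le10$ and $w\in G$ has $r=d(w,e)\le r_0$, then
\begin{equation}\label{eq:hol}
wn_{x'}=n_x\bar n_{y'}\ell,\qquad d\mu_{gw}(x')=(1+O(r))\,d\mu_g(x),
\end{equation}
where $x'$, $y'$, and $\ell\in L$ are smooth functions of $(x,w)$ with $|x'-x|$, $|y'|$, $d(\ell,e)\ll r$. The second formula holds because $gwn_{x'}$ and $gn_x$ are $O(r)$ apart and have the same forward endpoint. The $\mathfrak l$-component of $\Ad(n_{-x})\log\bar n_y$ is $[y,x]$. Hence
\begin{equation}\label{eq:bracket}
\ell=\exp\bigl([y,x]+O(|y|^2)\bigr)\qquad\text{when }w=\bar n_y.
\end{equation}

The global measure formula of Sullivan and Stratmann--Velani \cite{SV95} says, in these coordinates, that $\mu_g(B_1)\asymp V(g)^{k-\delta}$ for $g\in\Omega$. Here $k$ is the rank of the cusp containing $go$, if any, and $0<k<2\delta$. Put $\Delta=\delta-\max|k-\delta|>0$, with $\Delta=\delta$ if there are no cusps. Since $\mu_g(B_{e^{-t}})=e^{-\delta t}\mu_{ga_t}(B_1)$ and $h$ is $1$-Lipschitz,
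\begin{equation}\label{eq:doubling}
\mu_g(B_1)\gg V(g)^{-\delta},\qquad (r/R)^{2\delta}\ll\frac{\mu_g(B_r)}{\mu_g(B_R)}\ll(r/R)^\Delta\quad(g\in\Omega,\ r\le R).
\end{equation}

We use the following theorem of Li--Pan--Sarkar \cite[Theorem 1.1]{LPS25}. The convex cocompact case is due to Sarkar--Winter \cite{SW21}.

\begin{theorem}\label{thm:base}
For $\alpha\in(0,1]$ there exist $\eta,C>0$ such that
\[
|\m(U_t\phi\cdot\psi)-\m(\phi)\m(\psi)|\le Ce^{-\eta t}\|\phi\|_\alpha\|\psi\|_\alpha
\]
for all $\phi,\psi\in C^\alpha(\Gamma\backslash G,\R)$ and $t>0$.
\end{theorem}

\subsection{Expanding horospheres}
For a function $f$ on $\Omega$ put
\[
\cA_Rf(g)=\frac1{\mu_g(B_1)}\int_{B_R}f(gn_x)\,d\mu_g(x),\qquad\cA=\cA_3 .
\]

\begin{lemma}\label{lem:drift}
Fix $0<\beta<\Delta/2$. Then $\cA U_tV^\beta\ll e^{-\beta t/2}V^\beta+1$ on $\Omega$ for all $t\ge0$, and $\m(V^\beta)<\infty$.
\end{lemma}

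\begin{proof}
We first claim that
\begin{equation}\label{eq:onestep}
\cA_1U_tV^\beta\ll e^{-\beta t}V^\beta+e^{2\beta t}.
\end{equation}
This is clear if $h(g)\le t+O(1)$. Otherwise all points $gn_xa_to$ with $|x|\le1$ lie in the same horoball as $go$. Take upper half space coordinates in which $gn_xa_to=(x,e^{-t})$. If the horoball is centered at $\infty$, then $V(gn_xa_t)=e^{-t}V(g)$. If it is centered at $x_0$, then
\[
\frac{V(gn_xa_t)}{V(g)}=\frac{e^{-t}(1+|x_0|^2)}{|x-x_0|^2+e^{-2t}}\ll e^{-t}(1+|x-x_0|^{-2}).
\]
By \eqref{eq:doubling} and $2\beta<\Delta$, we have $\int_{B_1}|x-x_0|^{-2\beta}d\mu_g\ll\mu_g(B_1)$. This proves \eqref{eq:onestep}.

The number $\cA_1f(gn_xa_t)$ is the $\mu_g$-average of $f(gn_{x'}a_t)$ over $|x'-x|<e^{-t}$. So Fubini's theorem and \eqref{eq:doubling} give $\cA_RU_tf\ll\cA_{R+e^{-t}}U_t\cA_1f$ for $f\ge0$ and $R\le5$. Apply this to $f=U_sV^\beta$ for a large fixed $s\ge1$. By \eqref{eq:onestep},
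\[
\cA_RU_{t+s}V^\beta\le e^{-\beta s/2}\cA_{R+e^{-t}}U_tV^\beta+O(1).
\]
Iterate from $R=3$ until the time is less than $s$. The radii stay below $5$, and the first assertion follows.

By \eqref{eq:sym} and \eqref{eq:doubling}, $\m(f)\asymp\m(\cA f)$ for $f\ge0$. Hence, for $R\ge1$,
\[
\m(\min(V^\beta,R))\ll\m(\cA U_t\min(V^\beta,R))\ll\m(\min(e^{-\beta t/2}V^\beta+1,R)).
\]
Let $t\to\infty$ and then $R\to\infty$.
\end{proof}

\begin{lemma}\label{lem:equi}
There exists $\eta_0\in(0,1)$ such that for every $\Gamma$-invariant Lipschitz function $\Phi\ge0$ on $\Omega$, all $g\in\Omega$, and all $t\ge0$,
\[
\cA U_t\Phi(g)\ll\m(\Phi)+V(g)^{O(1)}e^{-\eta_0t}\|\Phi\|_\Lip .
\]
\end{lemma}

\begin{proof}
Extend $\Phi$ to $\Gamma\backslash G$ with the same norm. Use the coordinates $(x,y,\ell)\mapsto gn_x\bar n_{y'}\ell$, with $y'$ as in \eqref{eq:hol} for $w=\bar n_y$. This frame has endpoints $(gn_x)^+$ and $(g\bar n_y)^-$. So the lift of $\m$ to $G$ has density $\asymp1$ with respect to $d\mu_g(x)\,d\bar\mu_g(y)\,d\ell$.

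For small $\epsilon$, let $\psi=\chi(x/6)\chi(y/\epsilon)\chi(d(\ell,e)/\epsilon)$ and let $\psi^\Gamma$ be its sum over $\Gamma$. By \eqref{eq:doubling}, $J=\m(\psi^\Gamma)\gg(\epsilon/V(g))^{O(1)}$. Since $d(go,\Gamma o)\le h(g)+O(1)$, at most $O(V(g)^{O(1)})$ terms of the sum are nonzero at any point. Thus $\|\psi^\Gamma\|_\Lip\ll V(g)^{O(1)}/\epsilon$. On the support of $\psi$ we have $d(gn_x\bar n_{y'}\ell a_t,gn_xa_t)\ll\epsilon$. Therefore
\[
\cA U_t\Phi(g)\ll J^{-1}\m(U_t\Phi\cdot\psi^\Gamma)+\epsilon\|\Phi\|_\Lip .
\]
Apply Theorem \ref{thm:base} and take $\epsilon\asymp e^{-\eta_0t}$ with $\eta_0$ small.
\end{proof}

\section{Fourier decay and an uncertainty principle}\label{sec:fup}
For $g\in\Omega$ put $Z(g)=\int\chi\,d\mu_g\asymp\mu_g(B_1)$ and
\[
d\nu_g(x)=\frac{\chi(x)}{Z(g)}d\mu_g(x),\qquad dp_g(x)=\frac{\chi(x)}{Z(gn_x)}d\mu_g(x),\qquad Pf(g)=\int f(gn_x)\,dp_g(x).
\]
Then $\nu_g$ is a probability measure and $dp_g/d\nu_g\asymp1$. By \eqref{eq:sym}, the adjoint of $P$ is $P^*f(g)=\int f(gn_x)\,d\nu_g(x)$. In particular $\m(Pf)=\m(f)$. Define $\bar\nu_g$ likewise from $\bar\mu_g$.

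Let $g,gw\in\Omega$ with $r=d(w,e)\le r_0$. By \eqref{eq:hol} and \eqref{eq:doubling}, $Z(gw)=(1+O(r))Z(g)$. Applying this also at the points $gn_x$, we obtain, for any $f$,
\begin{equation}\label{eq:compare}
\int f\,dp_{gw}=\int f(x')\,dp_g(x)+O\Bigl(\frac r{\mu_g(B_1)}\int_{B_2}|f(x')|\,d\mu_g(x)\Bigr).
\end{equation}

\begin{lemma}\label{lem:fourier}
There exists $\tau\in(0,1)$ such that $|\hat\nu_g(\xi)|\ll V(g)^{O(1)}|\xi|^{-\tau}$ for all $g\in\Omega$ and $\xi\ne0$.
\end{lemma}

\begin{proof}
Assume $|\xi|\ge1$. Put $E_\xi(g)=|\int e^{i\xi\cdot x}dp_g(x)|$. By \eqref{eq:compare}, $\|E_\xi\|_\Lip\ll1+|\xi|$. For $t\ge0$ and $x_1\in\supp\mu_g$ we have
\[
1=\int\frac{e^{\delta t}\chi(e^t(x_1-x))}{Z(gn_{x_1}a_t)}\,d\mu_g(x).
\]
Insert this in $Z(g)^{-1}\int e^{i\xi\cdot x_1}\chi(x_1)\,d\mu_g(x_1)$, and replace $\chi(x_1)$ by $\chi(x)$ at a cost of $O(e^{-t})$. The integral over $x_1$ then has modulus $E_{e^{-t}\xi}(gn_xa_t)$. So Lemma \ref{lem:equi} gives
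\begin{equation}\label{eq:fd}
|\hat\nu_g(\xi)|\ll\m(E_{e^{-t}\xi})+V(g)^{O(1)}e^{-\eta_0t}(1+e^{-t}|\xi|).
\end{equation}
Let $R=|\xi|^{\eta_0/4}=e^{-t_0}|\xi|$, and average \eqref{eq:fd} over $t\in[t_0,t_0+1]$. The last term is $\ll V(g)^{O(1)}|\xi|^{-\eta_0/2}$. Since $\m$ is $M$-invariant, we may also average the first term over rotations $m\xi$ of $\xi$. The average of $\exp(ie^{-t}m\xi\cdot v)$ over $t$ and $m$ is $O((R|v|)^{-1/2})$; use the $t$-integral if $n=2$ and the spherical integral if $n\ge3$. Expanding the square and using \eqref{eq:doubling} for the pairs with $|x-x_1|\le R^{-1/2}$, we get
\[
\int_{t_0}^{t_0+1}\m(E^2_{e^{-t}\xi})\,dt\ll R^{-1/4}+R^{-\Delta/2}.
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

Let $\{X_j\}$ be an orthonormal basis of $\mathfrak l$. A unitary representation $\sigma$ of $L$ has \emph{frequency} $\lambda$ if $\sum_jd\sigma(X_j)^2=-\lambda^2$. In that case $\|d\sigma(X)\|\le\lambda|X|$, so $\sigma$ is $O(\lambda)$-Lipschitz in operator norm.

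\begin{proposition}\label{pro:fup}
There exists $c>0$ with the following property. Let $\nu,\bar\nu$ be probability measures on $B_1$ whose Fourier transforms are bounded by $D|\xi|^{-\tau}$, where $D\ge1$. Let $(\sigma,\cH)$ have frequency $\lambda\ge1$, and put $r=\lambda^{-3/4}$. Then the operator
\[
\mathcal Tf(y)=\int\sigma(\exp(-r[y,x]))f(x)\,d\nu(x)
\]
from $L^2(\nu,\cH)$ to $L^2(\bar\nu,\cH)$ has norm $\ll D^{1/2}\lambda^{-c}$.
\end{proposition}

\begin{proof}
We may assume that $\lambda$ is large. For $\zeta\in\mathfrak l^*$, let $\mathcal T_\zeta$ be the scalar operator with kernel $e^{-i\zeta([y,x])}$. Write $\zeta([y,x])=Q_\zeta y\cdot x$. The brackets span $\mathfrak l$, so there is a unit vector $v$ with $|Q_\zeta y|\gg|\zeta||y\cdot v|$ for all $y$. Any slab of width $s$ orthogonal to $v$ has $\bar\nu$-measure $\ll s\int_{|t|\le1/s}|\hat{\bar\nu}(tv)|\,dt\ll Ds^\tau$. Bounding $\|\mathcal T_\zeta\mathcal T_\zeta^*\|$ by the Hilbert--Schmidt norm and taking $s=|\zeta|^{-1/2}$, we get
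\begin{equation}\label{eq:scalar}
\|\mathcal T_\zeta\|^4\le\iint|\hat\nu(Q_\zeta(y-y_1))|^2\,d\bar\nu(y)\,d\bar\nu(y_1)\ll D^2|\zeta|^{-\tau/2}\qquad(|\zeta|\ge1).
\end{equation}

Fix $N$ with $(N-1)\tau/4>\dim\mathfrak l+1$, and fix $y_0,y_N\in B_1$. Let $x_1,\dots,x_N$ have law $\nu$ and $y_1,\dots,y_{N-1}$ law $\bar\nu$, all independent. Put $Y=\sum_{i=1}^N[y_i-y_{i-1},x_i]$. Then $\mathbb Ee^{i\zeta(Y)}$ is the kernel of $(\mathcal T_\zeta\mathcal T_\zeta^*)^N$ at $(y_0,y_N)$, so its modulus is at most $\|\mathcal T_\zeta\|^{2N-2}$. By \eqref{eq:scalar}, the bounded random variable $Y$ has a density $\varphi$ with $\|\varphi\|_{C^1}\ll D^N$.

For bounded $Y_i\in\mathfrak l$ we have $\prod_{i=1}^{2N}\exp(rY_i)=\exp(r\sum Y_i+O(r^2))$. Hence the kernel of $(\mathcal T\mathcal T^*)^N$ at $(y_0,y_N)$ is
\[
\mathcal K+O(\lambda r^2),\qquad\text{where }\ \mathcal K=\int\varphi(Y)\sigma(\exp(rY))\,dY .
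\]
In the coordinates $Y\mapsto\exp(rY)$, the left invariant vector field $X_j$ is $r^{-1}$ times a vector field bounded in $C^1$. Integration by parts gives $\|\mathcal K\,d\sigma(X_j)\|\ll D^N/r$. Since $\mathcal K=-\lambda^{-2}\sum_j\mathcal K\,d\sigma(X_j)^2$, we get $\|\mathcal K\|\ll D^N/(r\lambda)$. Thus $\|\mathcal T\|^{2N}\ll D^N\lambda^{-1/4}$.
\end{proof}

\section{Twisted transfer operators and their spectral bounds}\label{sec:transfer}

\subsection{Transfer operators}
Let $\cH$ carry commuting unitary representations $\pi$ of $\Gamma$ and $\rho$ of $M$, where $\rho$ is a multiple of an irreducible representation. Let $-|\rho|^2$ be its Casimir eigenvalue. For $z=a+ib$ with $|a|\le\frac14$, define a representation of $L$ by $\sigma(a_tm)=e^{-ibt}\rho(m)$. Its frequency is $\lambda=(b^2+|\rho|^2)^{1/2}$.

Fix $\beta=\Delta/5$ and $W=V^\beta$, so that Lemma \ref{lem:drift} applies to $W$ and to $W^2$. Let $\mathcal B$ be the Banach space of maps $F:\Omega\to\cH$ with $F(\gamma gm)=\pi(\gamma)\rho(m)^{-1}F(g)$ and finite norm $\|F\|=\|F\|_0+|F|_1$, where
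\[
\|F\|_0=\sup_\Omega\frac{|F|}W,\qquad|F|_1=\sup_{0<d(g,g')\le1}\frac{|F(g)-F(g')|}{d(g,g')W(g)} .
\]
Fix a smooth probability density $\theta_0$ on $\R$ that is positive exactly on $(0,1)$. For $T\ge1$ put $\theta(t)=\theta_0(t-T)$ and $E=e^{|a|T}$. Define
\[
\Theta_z=\int\theta(t)e^{-zt}U_t\,dt,\qquad\Psi_z=P\Theta_z .
\]
We call $\Psi_z$ the \emph{twisted transfer operator}. It preserves the equivariance condition because $\chi$ is radial.

\begin{lemma}\label{lem:LY}
Let $F\in\mathcal B$ and $H=\Theta_zF$. Let $g,gw\in\Omega$ with $r=d(w,e)\le r_0$, and let $\ell=\ell(x,w)$ be as in \eqref{eq:hol}. Then
\begin{equation}\label{eq:key}
\Psi_zF(gw)=\int\sigma(\ell)^{-1}H(gn_x)\,dp_g(x)+O\bigl(rEW(g)(\|F\|_0+e^{-T}|F|_1)\bigr).
\end{equation}
Moreover,
\begin{gather}
|H|\ll E\|F\|_0\,U_TW,\qquad|\Psi_zF|\ll E\|F\|_0(e^{-\beta T/2}W+1),\label{eq:sup}\\
|\Psi_zF|_1\ll E\bigl((1+\lambda)\|F\|_0+e^{-T}|F|_1\bigr).\label{eq:LY}
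\end{gather}
For fixed $T$, the map $z\mapsto\Psi_z$ is continuous in operator norm.
\end{lemma}

\begin{proof}
The bounds \eqref{eq:sup} follow from Lemma \ref{lem:drift} and the fact that $\log W$ is Lipschitz. For $g_1\in\Omega$ and $\ell=a_sm$, a change of variables gives
\[
H(g_1\ell)=\sigma(\ell)^{-1}\int\theta(t-s)e^{as}e^{-zt}F(g_1a_t)\,dt ,
\]
and $\theta(t-s)e^{as}=\theta(t)+O(|s|)$ for small $s$. Also $d(g_1\bar n_{y'}a_t,g_1a_t)\ll e^{-t}|y'|$. So if $g_1\bar n_{y'}\in\Omega$ and $|y'|,d(\ell,e)\ll r$, then
\[
H(g_1\bar n_{y'}\ell)=\sigma(\ell)^{-1}H(g_1)+O\bigl(rE\,W(g_1a_T)(\|F\|_0+e^{-T}|F|_1)\bigr).
\]
Take $g_1=gn_x$, so that $g_1\bar n_{y'}\ell=gwn_{x'}$. Then \eqref{eq:compare} and $\cA U_TW\ll W$ give \eqref{eq:key}. Since $\sigma(\ell)^{-1}=1+O(\lambda r)$, we get \eqref{eq:LY} for pairs at distance at most $r_0$. For the other pairs use \eqref{eq:sup}.

For fixed $T$ and $\rho$, the same estimates apply with $\theta(t)e^{-zt}$ replaced by any $C^1$ function supported in $[T,T+1]$, with bounds proportional to its $C^1$ norm. This gives the continuity.
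\end{proof}

\subsection{Spectral bounds}
Put $\|F\|_{(\lambda)}=\|F\|_0+\lambda^{-2}|F|_1$. The first bound below needs no hypothesis on $\pi$.

\begin{theorem}\label{thm:large}
There exist $\lambda_0,A_0,\eta_1>0$, depending only on $\Gamma$, such that if $\lambda\ge\lambda_0$, $|a|\le\eta_1$, and $A_0\log\lambda\le T\le2A_0\log\lambda$, then $\|\Psi_z^2F\|_{(\lambda)}\le\frac12\|F\|_{(\lambda)}$ for all $F\in\mathcal B$.
\end{theorem}

\begin{theorem}\label{thm:small}
There exists $T_0$ such that if $T=T_0$ and $\pi$ has a gap, then $\Psi_{ib}$ has spectral radius less than $1$ on $\mathcal B$ for all $b\in\R$ and all $\rho$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Take $A_0\ge2$ and $\|F\|_{(\lambda)}=1$, so that $e^{-T}|F|_1\le1$. Put $H=\Theta_zF$, $F_1=\Psi_zF$, and $\Phi=|F_1|^2/W^2$. By Lemma \ref{lem:LY},
\[
\|F_1\|_0\ll E,\qquad|F_1|_1\ll E\lambda,\qquad|\Psi_z^2F|_1\ll E^2\lambda,\qquad\|\Phi\|_\Lip\ll E^2\lambda .
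\]

\emph{Step 1: $\Phi$ is small on average.} Let $r=e^{-s}=\lambda^{-3/4}$ and $g\in\Omega$. If $y\in\supp\bar\nu_{ga_{-s}}$, then $g\bar n_{ry}=ga_{-s}\bar n_ya_s\in\Omega$. By \eqref{eq:key} and \eqref{eq:bracket},
\[
F_1(g\bar n_{ry})=\int\sigma(\exp(-r[y,x]))f(x)\,d\nu_g(x)+O(\lambda^{-1/2}EW(g)),
\]
where $f(x)=H(gn_x)\frac{dp_g}{d\nu_g}(x)$. By \eqref{eq:sup} and Lemma \ref{lem:drift} for $W^2$, we have $\|f\|_{L^2(\nu_g)}\ll EW(g)$. Lemma \ref{lem:fourier} and Proposition \ref{pro:fup} therefore give
\[
\int\Phi(g\bar n_{ry})\,d\bar\nu_{ga_{-s}}(y)\ll E^2\min\bigl(1,(V(g)V(ga_{-s}))^{O(1)}\lambda^{-2c}\bigr)+E^2\lambda^{-1}.
\]
Integrate over $g$. The left side becomes $\asymp\m(\Phi)$, by the stable version of \eqref{eq:sym} and the $A$-invariance of $\m$. On the right use $\min(1,X)\le X^\epsilon$ with $\epsilon$ small, the Cauchy--Schwarz inequality, and $\m(W)<\infty$. We obtain $\m(\Phi)\ll E^2\lambda^{-c_1}$, where $c_1>0$ does not depend on $A_0$.

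\emph{Step 2: a pointwise bound.} Suppose that $V(g)\le\lambda$. Since $|F_1|=W\Phi^{1/2}$, the Cauchy--Schwarz inequality and Lemmas \ref{lem:drift} and \ref{lem:equi} give
\[
\frac{|\Psi_zF_1(g)|}{W(g)}\ll E\sup_{T\le t\le T+1}(\cA U_t\Phi(g))^{1/2}\ll E^2\bigl(\lambda^{-c_1}+\lambda^{O(1)}e^{-\eta_0T}\bigr)^{1/2}.
\]
Fix $A_0$ so large that this is $\ll E^2\lambda^{-c_1/2}$. If $V(g)>\lambda$, then \eqref{eq:sup} gives
\[
|\Psi_zF_1(g)|/W(g)\ll E^2(e^{-\beta T/2}+\lambda^{-\beta})\ll E^2\lambda^{-\beta}.
\]
Altogether $\|\Psi_z^2F\|_{(\lambda)}\ll E^2\lambda^{-c_2}$ with $c_2>0$. Since $E^2\le\lambda^{4A_0\eta_1}$, it remains to take $\eta_1$ small and $\lambda_0$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Write $\Psi=\Psi_{ib}$. By Lemma \ref{lem:LY} we can fix $T=T_0$ such that
\[
|\Psi F|\le\|F\|_0(\tfrac14W+O(1)),\qquad|\Psi F|_1\le O(1+\lambda)\|F\|_0+\tfrac12|F|_1 .
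\]
Suppose that the spectral radius is at least $1$. A spectral value $\zeta$ of maximal modulus is an approximate eigenvalue. So there are $F_j$ with $\|F_j\|=1$ and $\|\Psi F_j-\zeta F_j\|\to0$, where $|\zeta|\ge1$.

\emph{Step 1: an eigenfunction.} The second inequality shows that $\liminf\|F_j\|_0>0$. Choose $g_j$ with $|F_j(g_j)|\ge\frac12\|F_j\|_0W(g_j)$. The first inequality shows that $W(g_j)$ is bounded. After translating by $\Gamma$, the $g_j$ lie in a compact set.

Let $\cH^\omega$ be the ultrapower of $\cH$ along a nonprincipal ultrafilter. It carries $\pi$ and $\sigma$, with the same gap and frequency. The $F_j$ are locally uniformly Lipschitz. So $F(g)=(F_j(g))_j$ defines a continuous equivariant map $F:\Omega\to\cH^\omega$ with $F\not\equiv0$, $|F|\le W$, and $\Psi F=\zeta F$.

Let $\Psi^+=P\Theta_0$, acting on scalar functions. Then $|\zeta||F|\le\Psi^+|F|$ and $\m(\Psi^+|F|)=\m(|F|)<\infty$. Hence $|\zeta|=1$ and, by continuity, $|\Psi F|=|F|=\Psi^+|F|$ everywhere on $\Omega$.

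The map $F$ has no zeros. Indeed, if $F(g)=0$, iterating the last equality shows that $F(gn_xa_t)=0$ for all $x\in\supp\nu_g$ and all large $t$. By mixing and \eqref{eq:hol}, these points are dense in $\Gamma\backslash\Omega$, which would force $F\equiv0$.

\emph{Step 2: invariance.} Put $u=F/|F|$. Equality in the triangle inequality gives
\[
e^{-ibt}u(gn_xa_t)=\zeta u(g)\qquad(g\in\Omega,\ x\in\supp\nu_g,\ T\le t\le T+1).
\]
Taking $x=0$ and varying $t$, we find $u(ga_s)=e^{ibs}u(g)$ for all $s$, and then $\zeta=1$. So $u(g\ell)=\sigma(\ell)^{-1}u(g)$ for $\ell\in L$. Also $u(gn_x)=u(g)$ whenever $g,gn_x\in\Omega$, first for small $x$ and then, after conjugating by $A$, for all $x$.

If $g,g\bar n_y\in\Omega$, then $|u(g)-u(g\bar n_y)|=|u(ga_t)-u(g\bar n_ya_t)|$ for all $t$. When $g^+$ is a radial limit point, this tends to $0$ along a sequence of returns to a compact subset of $\Gamma\backslash\Omega$. Radial points are dense in $\Lambda$, so by continuity $u(g\bar n_y)=u(g)$ in all cases.

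\emph{Step 3: $u$ is constant.} Choose $g_0\in\Omega$ on the axis of a loxodromic element $\gamma\in\Gamma$, so that $\gamma g_0=g_0a_lm$ with $l>0$. Let $x\in\supp\nu_{g_0}$, and let $y\in\supp\bar\mu_{g_0}$ be small. By \eqref{eq:hol} with $w=\bar n_y$ and Step 2,
\[
u(g_0)=u(g_0\bar n_yn_{x'})=u(g_0n_x\bar n_{y'}\ell)=\sigma(\ell)^{-1}u(g_0).
\]
Now let $y\in\supp\bar\mu_{g_0}$ be arbitrary. This support is invariant under $y\mapsto e^{-l}m^{-1}y$. Apply the last identity to $e^{-kl}m^{-k}y$, and let $k\to\infty$ along a sequence with $m^k\to e$. By \eqref{eq:bracket}, $d\sigma([y,x])u(g_0)=0$. The supports of $\nu_{g_0}$ and $\bar\nu_{g_0}$ both span $\R^{n-1}$, by Lemma \ref{lem:fourier}. So these brackets span $\mathfrak l$, and $\sigma(L)$ fixes $u(g_0)$.

Any frame in $\Omega$ can be reached from $g_0$ by changing one endpoint at a time along a horosphere, within $\Omega$, and then applying an element of $L$. Thus $u$ is constant. Its value is a $\Gamma$-invariant unit vector, which contradicts the gap.
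\end{proof}

\section{Proofs of Theorems \ref{thm:twisted} and \ref{thm:covers}}\label{sec:mixing}
It suffices to prove Theorem \ref{thm:twisted} with constants depending on $\pi$. Indeed, if representations $\pi_j$ with gap $\kappa$ violated the estimate with $C=j$ and $\eta=1/j$, their direct sum would have gap $\kappa$ and admit no constants at all. So fix $\pi$ with a gap, and let implied constants depend on it.

Suppose first that $\|F\|_\Lip,\|F'\|_\Lip\le1$. Write $(F,F')=\int\langle F,F'\rangle\,d\m$ and $\Upsilon(t)=(U_tF,F')$. Regard $m\mapsto F(gm)$ as an element of $L^2(M,\cH)$. Let $F_\rho(g)$ be its $\rho$-isotypic component for the left regular representation of $M$, and define $F'_\rho$ likewise. These lie in the space $\mathcal B$ attached to that component, on which $\Gamma$ acts by a multiple of $\pi$. Their Lipschitz norms are at most $1$. We have $\Upsilon=\sum_\rho\Upsilon_\rho$, where $\Upsilon_\rho(t)=(U_tF_\rho,F'_\rho)$.

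\begin{lemma}\label{lem:laplace}
There exists $\eta_2>0$ such that for every $\rho$, the Laplace transform $\hat\Upsilon_\rho(z)=\int_0^\infty e^{-zt}\Upsilon_\rho(t)\,dt$ extends holomorphically to $a>-2\eta_2$ and is $\ll(2+|b|+|\rho|)^{O(1)}$ there.
\end{lemma}

\begin{proof}
The bound is trivial for $a\ge\eta_2$. Consider a rectangle $|a|<2\eta_2$, $|b-b_0|<1$, and put $\lambda_*=2+|b_0|+|\rho|$. If $\eta_2$ is small enough, there is $T\ll\log\lambda_*$ such that $\sum_k\|\Psi_z^k\|\ll\lambda_*^{O(1)}$ uniformly on the rectangle. For large $\lambda_*$ this is Theorem \ref{thm:large}. For the remaining compact set of pairs $(b_0,\rho)$ it follows from Theorem \ref{thm:small} and the continuity of $z\mapsto\Psi_z$.

Put $\vartheta(t)=\mathbf 1_{t\ge0}\int_t^\infty\theta$ and $F_z=\int\vartheta(t)e^{-zt}U_tF_\rho\,dt$. Then $\|F_z\|\ll e^{O(T)}\ll\lambda_*^{O(1)}$. Since $\sum_{k\ge0}\theta^{*k}*\vartheta=\mathbf 1_{t\ge0}$, we have
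\begin{equation}\label{eq:series}
\hat\Upsilon_\rho(z)=\sum_{k\ge0}(\Theta_z^kF_z,F'_\rho)\qquad(a>0),
\end{equation}
and each term is entire in $z$. We use the telescoping identity
\[
\Theta_z^k=\Psi_z^k+\sum_{j=0}^{k-1}\Theta_z^j(1-P)\Theta_z\Psi_z^{k-1-j}.
\]
The operator $P^*$ averages over unstable pieces of size $1$, so $|(1-P^*)U_{-t}F'_\rho|\ll e^{-t}$ for $t\ge0$. Hence, for any integrable equivariant $H$,
\[
|(\Theta_z^j(1-P)H,F'_\rho)|\ll e^{j(|a|(T+1)-T)}\m(|H|)\le e^{-j/2}\m(|H|).
\]
As $\m(W)<\infty$, we conclude that
\[
\sum_k|(\Theta_z^kF_z,F'_\rho)|\ll e^{O(T)}\sum_k\|\Psi_z^kF_z\|_0\ll\lambda_*^{O(1)}.
\]
So \eqref{eq:series} converges uniformly on the rectangle. The extensions agree on overlaps, because every overlap meets the half plane $a>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twisted}]
Let $0<\epsilon<1$ and $\Upsilon^\epsilon=\sum_{|\rho|\le1/\epsilon}\Upsilon_\rho$. This sum has $O(\epsilon^{-O(1)})$ terms. Since $F$ is Lipschitz along $M$, we have $\sum_\rho|\rho|^2|F_\rho(g)|^2\ll1$, and so $\Upsilon=\Upsilon^\epsilon+O(\epsilon)$. The function $\Upsilon^\epsilon$ is $O(1)$-Lipschitz. For $t\ge1$ it therefore differs by $O(\epsilon)$ from the convolution of $\mathbf 1_{t\ge0}\Upsilon^\epsilon$ with $\epsilon^{-1}\theta_0(\cdot/\epsilon)$. That convolution equals
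\[
\frac1{2\pi i}\int_{a=1}e^{zt}\,\hat\Upsilon^\epsilon(z)\,\hat\theta_0(\epsilon z)\,dz .
\]
The Laplace transform $\hat\theta_0$ decays rapidly on vertical lines, so Lemma \ref{lem:laplace} lets us move the contour to $a=-\eta_2$. This gives $|\Upsilon(t)|\ll\epsilon+\epsilon^{-O(1)}e^{-\eta_2t}$. Taking $\epsilon=e^{-\eta t}$ with $\eta$ small proves the case $\alpha=1$.

For general $\alpha$, convolve $F$ and $F'$ on the right with a smooth approximate identity on $G$ at scale $\epsilon$. The results are sections, with Lipschitz norm $O(\epsilon^{-1})$ and uniform error $O(\epsilon^\alpha)$ relative to the H\"older norms. Again take $\epsilon$ to be a small power of $e^{-t}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:covers}]
We have $\int\phi(xa_t)\psi(x)\,d\m'=(U_tF_\phi,F_\psi)$. Assume (1), and split $\ell^2(\Gamma'\backslash\Gamma)$ into the constants and $\ell^2_0$. Theorem \ref{thm:base} applies to the first part and gives the main term. Theorem \ref{thm:twisted} applies to the second. This proves (2).

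If (1) fails, there are $\Gamma_j\in\mathcal F$ and real unit vectors $v_j\in\ell^2_0(\Gamma_j\backslash\Gamma)$ with $|\pi_j(\gamma)v_j-v_j|\to0$ for every $\gamma\in\Gamma$. Fix $0\le f\in C_c^\infty(G)$ whose sum $f^\Gamma$ over $\Gamma$ has $\m(f^\Gamma)>0$. The sections $F_j(g)=\sum_\gamma f(\gamma^{-1}g)\pi_j(\gamma)v_j$ have bounded norms and come from functions of mean zero. For fixed $t$, the number $(U_tF_j,F_j)$ is a fixed finite linear combination of the coefficients $\langle\pi_j(\gamma)v_j,v_j\rangle$. So it tends to $\m(U_tf^\Gamma\cdot f^\Gamma)$ as $j\to\infty$. This limit tends to $\m(f^\Gamma)^2>0$ as $t\to\infty$, and (2) fails.
\end{proof}

\section{Expansion modulo arbitrary integers}\label{sec:expansion}
In this section $\Gamma$ is as in Theorem \ref{thm:expansion}, and the notation starts afresh. Take $S$ symmetric and let $\mu$ be the uniform measure on $S\cup\{1\}$. Implied constants depend only on $\Gamma$ and $S$, except as shown by subscripts.

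\subsection{Reductions and known results}
It suffices to prove the theorem for a finite index subgroup, or for the preimage of that subgroup in the integer points of the simply connected cover. Both reductions are standard; see \cite[\S1.3]{HdS24}. So we may assume that $\Gamma<\prod_i\mathbf H_i(\cO_{\K_i})$ is Zariski dense in $\prod_i\mathrm{Res}_{\K_i/\Q}\mathbf H_i$, where $\mathbf H_i<\SL_{N_i}$ is simply connected and absolutely almost simple over a number field $\K_i$. Put
\[
\cO=\prod_i\cO_{\K_i},\qquad\mathcal M=\prod_i\mathrm{Mat}_{N_i}(\cO_{\K_i}),\qquad\g=\mathcal M\cap\prod_i\Lie(\mathbf H_i).
\]
Then $\g$ is a Lie algebra over $\cO$ and a direct summand of the $\cO$-module $\mathcal M$, and $[\g,\g]$ has finite index in $\g$. For an ideal $I$ of finite index in $\cO$, put $\Gamma(I)=\Gamma\cap(1+I\mathcal M)$ and $\Gamma_I=\Gamma/\Gamma(I)$.

By strong approximation \cite{Wei84,Nor87}, after passing once more to a finite index subgroup we have $\Gamma_q=\prod_{p^m\|q}\Gamma_{p^m}$. Moreover, there is $p_0\ge5$ such that for $p>p_0$ the group $\Gamma_{p^m}$ is perfect and generated by elements of $p$-power order. A finite linear group of degree less than $(p-1)/2$ has a normal Sylow $p$-subgroup \cite{FT61}. So for $p>p_0$, nontrivial representations of $\Gamma_{p^m}$ have dimension at least $p^{1/2}$.

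We also use the following results.
\begin{enumerate}
\item[(E1)] There is $\kappa_0>0$ such that every irreducible representation of a congruence quotient factors through some $\Gamma_q$ for which its dimension is at least $\kappa_0q^{\kappa_0}$ \cite[\S1.2 and the appendix on quasirandomness]{HdS24}. This is stated there for simply connected semisimple groups.
\item[(E2)] For fixed $L$, the representations $\ell^2_0(\Gamma_{q^L})$ with $q$ square-free have a common gap \cite[Theorem 1]{Gol19}.
\item[(E3)] If all nontrivial representations of a finite group have dimension at least $D$, then three subsets of density greater than $D^{-1/3}$ have product equal to the whole group (Gowers; see \cite{NP11}).
\item[(E4)] In a finite perfect group with $d$ generators, every element is a product of $O_d(1)$ commutators \cite{NS07}.
\end{enumerate}
The last input is this special case of a theorem of He and de Saxc\'e \cite[Theorem 1.1]{HdS25}.

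\begin{theorem}\label{thm:torus}
Let $\mu'$ be a finitely supported probability measure on $\GL_d(\Z)$ whose support generates a group with connected semisimple Zariski closure. Let $V_0\subset\R^d$ be the sum of the simple submodules on which this closure acts through a compact group. Let $a\in\Z^d$ be a frequency whose orbit spans the dual of $\R^d$. There exist $C,c>0$ with the following property. If $x\in\R^d/\Z^d$, $0<t<\frac12$, $n\ge C\log\frac1t$, and $|\widehat{\mu'^{*n}*\delta_x}(a)|\ge t$, then $x$ is within $e^{-cn}$ of $u/b+v$ for some $u\in\Z^d$, some integer $1\le b\le t^{-C}$, and some $v\in V_0$ with $|v|\le t^{-C}$.
\end{theorem}

\subsection{Exponential sums and sumsets}
Let $\mathcal E=\End_\cO(\g)$.

\begin{lemma}\label{lem:expsum}
There exist $C,\tau>0$ such that for every character $\xi$ of $(\mathcal E,+)$ of finite order $r$ and all $n\ge C\log r$, we have $|\int\xi(\Ad g)\,d\mu^{*n}(g)|\ll r^{-\tau}$.
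\end{lemma}

\begin{proof}
We may assume that $r$ is large. The group $\Gamma$ acts on $\mathcal E$ by left multiplication, and hence on the dual torus. The integral is the Fourier coefficient, at the frequency $\mathrm{Id}\in\mathcal E$, of the walk started at $\xi$. Over $\mathbb C$ the adjoint representation is a sum of inequivalent irreducible representations, one for each embedding of each $\K_i$. So $\Ad(\Gamma)$ spans $\mathcal E\otimes\R$, and Theorem \ref{thm:torus} applies.

Let $C_1$ be its constant, put $t=r^{-1/(2C_1)}$, and suppose that the integral has modulus at least $t$. Then $\xi-u/b$ lifts to a rational vector $w$, of denominator at most $r^{3/2}$ and norm $O(r^{1/2})$, lying within $e^{-cn}$ of $V_0$. Since $b<r$, we have $w\ne0$. Thus $w$ has a nonzero component in the $\K_i$-vector space attached to some factor $\mathbf H_i$. This factor is noncompact at some archimedean place, because $\mathbf H_i(\cO_{\K_i})$ is infinite. By the product formula, the component of $w$ at that place has norm $\gg r^{-O(1)}$. The corresponding component of $V_0$ is zero. This is impossible if $n\ge C\log r$ with $C$ large.
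\end{proof}

\begin{lemma}\label{lem:sumset}
Let $Y$ be a random element of a finite abelian group with $D$ generators. Suppose that $|\mathbb E\xi(Y)|\le C\ord(\xi)^{-\tau}$ for all characters $\xi$, and put $M=\lceil(D+2)/\tau\rceil$. If $\mathbb P(Y\in B)\ge s$, then the $M$-fold sumset of $B$ has density $\gg_{C,D,\tau}s^M$.
\end{lemma}

\begin{proof}
There are at most $r^D$ characters of order $r$, so $\sum_\xi|\mathbb E\xi(Y)|^M\le C^M\sum_rr^{-2}$. By Fourier inversion, the sum of $M$ independent copies of $Y$ has bounded density with respect to the uniform measure. It lies in the sumset with probability at least $s^M$.
\end{proof}

\subsection{Growth of product sets}
Let $\mu_n$ be the image of $\mu^{*n}$ in $\Gamma_q$.

\begin{proposition}\label{pro:growth}
For every $\epsilon>0$ there exist $\epsilon'>0$ and $C\in\mathbb N$ such that the following holds for all large $q$. If $n\ge C\log q$ and $H\subset\Gamma_q$ satisfies $\mu_n(H)\ge q^{-\epsilon'}$, then $|(H^{-1}H)^C|\ge q^{-\epsilon}|\Gamma_q|$.
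\end{proposition}

\begin{proof}[Proof that Proposition \ref{pro:growth} implies Theorem \ref{thm:expansion}]
This is the argument of Bourgain--Gamburd \cite{BG08}. Take $\epsilon=\kappa_0/4$, and let $\epsilon''>0$ be small. Suppose that $q$ is large, $n\ge C\log q$, and $\|\mu_{2n}\|_2>q^{-\epsilon''}\|\mu_n\|_2$. The weighted Balog--Szemer\'edi--Gowers lemma \cite[Lemma 1.4.1]{Tao15} gives a $q^{O(\epsilon'')}$-approximate subgroup $H_0$ and an element $x$ with
\[
|H_0|\le q^{O(\epsilon'')}\|\mu_n\|_2^{-2},\qquad\mu_n(xH_0)\ge q^{-O(\epsilon'')}.
\]
By the proposition, $q^{-\epsilon}|\Gamma_q|\le|H_0^{2C}|\le q^{O(C\epsilon'')}\|\mu_n\|_2^{-2}$. For small $\epsilon''$ this gives
\begin{equation}\label{eq:flat}
|\Gamma_q|\,\|\mu_n\|_2^2\le q^{2\epsilon}.
\end{equation}
Since $q^{-O(1)}\le\|\mu_n\|_2\le1$, the norm can drop by a factor $q^{-\epsilon''}$ only a bounded number of times. So \eqref{eq:flat} holds for some $n\ll\log q$.

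Let $\pi$ be a nontrivial irreducible representation, with $q$ as in (E1). If $q$ is large, then \eqref{eq:flat} and the Plancherel formula give $\kappa_0q^{\kappa_0}\|\pi(\mu)\|^{2n}\le q^{\kappa_0/2}$. So $\|\pi(\mu)\|$ is bounded away from $1$. Bounded $q$ account for only finitely many $\pi$, each of which has a gap.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:growth}]
We choose a large integer $k$ in terms of $\epsilon$, then $\epsilon'\le k^{-k-1}$ and $C$ in terms of $k$, and finally take $q$ large. Let $A\subset\Gamma$ be the preimage of $H^{-1}H$. It is symmetric and contains $1$. For every $l\le n$, some left translate of $H$ has $\mu_l$-mass at least $q^{-\epsilon'}$, because $\mu_n=\mu_{n-l}*\mu_l$. Also $\mu^{*2n}(A)\ge q^{-2\epsilon'}$.

Write $q=\prod p^{m_p}$. The intervals $(L,kL]$ with $L\in\{k,k^2,\dots,k^k\}$ are disjoint. So for one such $L$, the primes with $m_p\in(L,kL]$ contribute at most $q^{1/k}$ to $q$. Put $J=kL$ and
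\[
q_1=\prod_{p>p_0,\ m_p\le L}p^{m_p},\qquad q_2=\prod_{m_p>J}p^{m_p},\qquad R=\prod_{p\mid q_2}p^{2\lceil m_p/J\rceil}.
\]
Then $q/(q_1q_2)\le q^{2/k}$, $R\le q^{4/J}$, $q_2\mid R^J$, and $\epsilon'\le1/J$.

\emph{Step 1: a short word.} In Steps 1 and 2 we may assume $q_2>1$. Let $l=\lceil C_1J^{-1}\log q\rceil$, and let $g,g'$ be independent with law $\mu^{*l}$. With probability at least $q^{-2\epsilon'}/|\Gamma_R|\ge q^{-O(1/J)}$, both lie over the translate of $H$ found above and $g\equiv g'\bmod R$. The projection of $\Gamma$ to each $\mathbf H_i$ is nonamenable, by the Tits alternative. By Kesten's theorem, the probability that $g^{-1}g'$ has a trivial component is $O(e^{-cl})$ for some $c>0$. So if $C_1=O(1)$ is large enough, there is $z\in A\cap\Gamma(R)$ of word length at most $2l$ with no trivial component.

Consider the ideal of $\cO$ generated by the entries of $z-1$, and let $I$ be its part supported above the primes dividing $R$. The entries have size $e^{O(l)}$, so
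\begin{equation}\label{eq:I}
I\subset R\cO,\qquad|\cO/I|\le q^{O(1/J)}.
\end{equation}
We work over $\hat\cO=\prod_{p\mid R}\cO\otimes\Z_p$, where $I$ has a generator $\varpi$. Since $p^2\mid\varpi$ for all $p\mid R$, the logarithm converges on $\Gamma(I)$. It maps $\Gamma(I^j)$ into $\varpi^j\g\otimes\hat\cO$ and is an isometry at each prime of $\hat\cO$. With $\bar\g=\g/I\g$, it follows that
\begin{equation}\label{eq:layer}
|\Gamma(I^j)/\Gamma(I^{j+1})|\le|\bar\g|\qquad(j\ge1).
\end{equation}
It also follows that $\log z=\varpi X$, where $X\in\g\otimes\hat\cO$ is nonzero modulo every prime of $\hat\cO$. Hence $\mathcal EX$ maps onto $\bar\g$. The exponential series gives $z^2\equiv1+2\varpi X\bmod\varpi^2$.

\emph{Step 2: the large exponents.} For $B\subset\Gamma$ and $j\ge1$ put
\[
Y_j(B)=\{Y\in\bar\g:\gamma\equiv1+\varpi^jY\bmod\varpi^{j+1}\text{ for some }\gamma\in B\}.
\]
Write $[B,B']$ for a set of commutators. Matrix multiplication shows that
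\begin{equation}\label{eq:rules}
Y_j(BB')\supset Y_j(B)+Y_j(B'),\qquad Y_{j+1}([B,B'])\supset[Y_1(B),Y_j(B')].
\end{equation}
We claim that $Y_j(A^{O_k(1)})$ has density at least $q^{-O_k(\epsilon')}$ in $\bar\g$ for $1\le j\le J$.

For $j=1$, let $Y=2\Ad(g)X$, where $g$ has law $\mu^{*2n}$. If $g\in A$, then $gz^2g^{-1}\in A^4$. So $Y\in Y_1(A^4)$ with probability at least $q^{-2\epsilon'}$. Let $\xi$ be a character of $\bar\g$ of order $r$, so that $r\le q^{O(1)}$. The character $e\mapsto\xi(2eX)$ of $\mathcal E$ has order $r$ or $r/2$. Lemma \ref{lem:expsum} gives $|\mathbb E\xi(Y)|\ll r^{-\tau}$. The claim for $j=1$ follows from Lemma \ref{lem:sumset} and \eqref{eq:rules}.

For the inductive step, let $Y=[U,U']$, where $U,U'$ are independent and uniform in $\bar\g$. Then $\mathbb E\xi(Y)$ is the reciprocal of the size of the image of the homomorphism $U\mapsto\xi([U,\cdot\,])$. The exponent of that image is the order of $\xi$ restricted to $[\bar\g,\bar\g]$, which is at least $\ord(\xi)/[\g:[\g,\g]]$. So $|\mathbb E\xi(Y)|\ll\ord(\xi)^{-1}$. Apply Lemma \ref{lem:sumset} to the set of brackets of the dense sets obtained for $1$ and $j$. By \eqref{eq:rules}, this gives the claim for $j+1$.

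For each $j\le J$, choose one representative $\gamma_j\in A^{O_k(1)}$ for each element of the $j$th dense set. The products $\gamma_1\cdots\gamma_J$ are distinct modulo $I^{J+1}$. By \eqref{eq:layer}, they have density at least $q^{-O_k(\epsilon')}$ in $\Gamma(I)/\Gamma(I^{J+1})$. By \eqref{eq:I}, $\Gamma(I)$ has index at most $q^{O(1/J)}$ and $\Gamma(I^{J+1})\subset\Gamma(q_2)$. Density cannot decrease on passing to a quotient. Therefore
\begin{equation}\label{eq:largeexp}
A^{O_k(1)}\text{ has density at least }q^{-O(1/J)-O_k(\epsilon')}\text{ in }\Gamma_{q_2}.
\end{equation}

\emph{Step 3: the small exponents.} The preimage of $H$ meets some coset of $\Gamma(R)$ in a set of $\mu^{*n}$-mass at least $q^{-O(1/J)}$. By (E2), if $C$ is large, the image of $\mu^{*n}$ in $\Gamma_{q_1}$ is at most twice the uniform measure. So this set has density at least $q^{-O(1/J)}$ in $\Gamma_{q_1}$. The same holds for $B=A\cap\Gamma(R)$, which contains a translate of it.

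Order the primes dividing $q_1$, and view the image of $B$ in $\prod_{p\mid q_1}\Gamma_{p^{m_p}}$ as the set of leaves of a tree of prefixes. We prune the tree from the last level to the first. At the level of $p$, call a node \emph{rich} if it has more than $p^{-1/6}|\Gamma_{p^{m_p}}|$ children. Keep either the rich nodes or the others, with all their descendants, whichever retains at least half of the leaves. Call $p$ \emph{good} in the first case. Let $\omega(q)$ be the number of prime factors of $q$. Counting the remaining leaves gives
\[
\prod_{p\text{ not good}}p^{1/6}\le2^{\omega(q)}q^{O(1/J)}.
\]
Put $q_1'=\prod_{p\text{ good}}p^{m_p}$. Since $m_p\le L=J/k$ and $2^{\omega(q)}=q^{o(1)}$, we get $q_1/q_1'\le q^{O(1/k)}$.

Now $B^3$ maps onto $\Gamma_{q_1'}$. To see this, choose three branches of the pruned tree one level at a time. At a good prime, (E3) lets us choose the three children with any prescribed product. At the other primes choose them arbitrarily.

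\emph{Step 4: joining the two parts.} The group $\Gamma_{q_1'}$ is perfect and has $|S|$ generators. Also $[\Gamma(R^j),\Gamma(R^j)]\subset\Gamma(R^{2j})$. So by (E4), if $A^s\cap\Gamma(R^j)$ maps onto $\Gamma_{q_1'}$, then so does $A^{O(s)}\cap\Gamma(R^{2j})$. Step 3 gives the case $j=1$. After $O(\log J)$ iterations, we find that $A^{O_k(1)}\cap\Gamma(q_2)$ maps onto $\Gamma_{q_1'}$.

Together with \eqref{eq:largeexp}, this shows that $A^{O_k(1)}$ has at least
\[
q^{-O(1/J)-O_k(\epsilon')}|\Gamma_{q_1'}||\Gamma_{q_2}|\ge q^{-O(1/k)-O_k(\epsilon')}|\Gamma_q|
\]
classes modulo $q$. Here we used $q/(q_1'q_2)\le q^{O(1/k)}$. Taking $k$ large and then $\epsilon'$ small proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:end}
We return to the notation of the introduction. The group $\tilde\Gamma$ is finitely generated and Zariski dense in $\mathbf G$, because $\Gamma$ has these properties and $\tilde\pi$ is an isogeny. A $\Z$-basis of $\cO_\K$ embeds it in $\GL_{N[\K:\Q]}(\Z)$. Its Zariski closure there is a subgroup of $\prod_\sigma\mathbf G^\sigma$, where $\sigma$ runs over the complex embeddings of $\K$, and it maps onto every factor. The radical of its identity component thus maps to a connected solvable normal subgroup of each $\mathbf G^\sigma$, and so is trivial. Hence Theorem \ref{thm:expansion} applies to $\tilde\Gamma$.

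Every nonzero ideal $\q$ contains a positive integer $q$, and then $\Gamma_\q\backslash\Gamma$ is a quotient of $\tilde\Gamma/\tilde\Gamma(q)$. So the representations $\ell^2_0(\Gamma_\q\backslash\Gamma)$ have a common gap. Apply Theorem \ref{thm:covers}, divide by $[\Gamma:\Gamma_\q]$, and use \eqref{eq:norms}. \qed

\end{document}
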